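\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^2}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Dv}{\operatorname{Div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}

\title[Singularities without compression]
{Singularities without compression for the Euler equations of gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth solutions of the two-dimensional non-isentropic compressible Euler equations that become singular in finite time while the divergence of the velocity and the gradient of the pressure stay arbitrarily small. There is no force, no boundary and no vacuum. The density gradient and the vorticity blow up at a single point, driven by the baroclinic torque. The singularity is neither a shock nor an implosion. The solution stays bounded in $W^{1,p}$ for a prescribed large $p$, and it conserves energy up to and including the singular time.
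\end{abstract}

\maketitle

\section{Introduction}

Two questions run through the theory of ideal fluids. The first is whether a smooth flow can lose its smoothness. The second, raised by Onsager \cite{O}, is how much smoothness must be lost before energy ceases to be conserved. For an incompressible fluid of constant density in three dimensions, the threshold in the second question is the H\"older exponent $\frac13$ \cite{CET,I}. Criteria for fluids of variable density were given by Leslie--Shvydkoy \cite{LS}, Feireisl et al.\ \cite{FGSW} and Chen--Yu \cite{CY}.

A variable density brings a new source of small scales. In the plane the vorticity $\omega$ satisfies
\[
\omega_t+\dv(\omega u)=\frac{\nabla^\perp\rho\cdot\nabla P}{\rho^2}.
\]
The right-hand side is the baroclinic torque. It turns density gradients into vorticity, which in turn steepens the density. Chen and Yu point to this effect, and to the resulting lack of control of $\nabla\rho$, as the reason for assuming $\nabla\rho\in L^p$ in their first criterion. Behind that assumption lies the question whether the torque alone can destroy a smooth flow.

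We answer this question for the full equations of gas dynamics,
\begin{equation}\label{Euler}
\begin{split}
&\rho_t+\dv(\rho u)=0,\\
&\rho(u_t+u\cdot\nabla u)+\nabla P=0,\\
&S_t+u\cdot\nabla S=0,\qquad P=\gamma^{-1}\rho^\gamma e^{S},
\end{split}
\end{equation}
on $\T=(\R/2\pi\mathbb Z)^2$. Here $S$ is the entropy and $\gamma>1$. The inhomogeneous incompressible Euler equations studied in \cite{CY} are the low Mach number limit of \eqref{Euler}; see \cite{MS}.

Smooth solutions of the compressible equations are known to break down \cite{Sid}, and away from vacuum two kinds of singularity have been described. One is the shock \cite{Chr,LSp,BSV}. The other is the implosion \cite{MRRS}, at which the vorticity may also blow up \cite{CCSV}. Both are caused by compression, and in both $\dv u$ is unbounded. To our knowledge, no singularity with bounded $\dv u$ has been constructed from smooth data.

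Singularities of incompressible fluids have recently been constructed by adding waves of ever shorter wavelength, each amplified by its predecessor. This program is due to C\'ordoba and Mart\'inez-Zoroa \cite{CM}. With La\'in-Sanclemente they applied it to the inhomogeneous Euler equations with a force of limited regularity \cite{CLM}, and Alp\"oge--Buckmaster \cite{AB} treated the Boussinesq equations with a smooth force. The force was removed for the three-dimensional Euler equations in \cite{OAI}; see also \cite{ABC,Z}. For further unforced incompressible models see \cite{Z2,Dai,Axi} and the work on the Boussinesq equations cited in \cite{Axi}. Blow-up in the presence of a boundary was proved earlier by Chen--Hou \cite{CH}.

The purpose of this paper is to produce a singularity of this type in a gas. There is a basic obstacle. The incompressible constructions solve the linearized equations as a boundary value problem in time, which is possible because the second variation of the action is coercive. In a gas the sound waves make the second variation indefinite, and they propagate through coefficients whose Lipschitz norms tend to infinity. The paragraphs below describe the main points of the proof and what is borrowed.

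\subsubsection*{Pressure}
We take from \cite{OAI} the idea of keeping the Hessian of the pressure bounded from above, by using waves with a lopsided profile, and of exploiting this bound in a boundary value problem in time. The coercivity behind it goes back to Brenier \cite{Br}. We apply it only to the solenoidal part of the displacement, and with the enthalpy-like function $h$ of Section \ref{sec2} in place of the pressure.

\subsubsection*{Sound waves}
The remaining part of the displacement is solved forward in time. The standard energy estimate would lose the factor $\exp\int\|\nabla u\|_\infty\,dt$, which is far too large. We avoid this loss by confining the large gradients to very small balls around one particle. A sound wave crosses such a ball too quickly to be amplified. This is made precise by a local energy estimate of Morawetz type, which also makes the coupling between the two parts of the displacement small. Proposition \ref{prop_lin}, which combines these facts, is the main new tool.

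\subsubsection*{Amplification}
Each wave creates a steep density front, and the next wave grows by the Rayleigh--Taylor instability of that front. The front must be nearly free of shear at that moment. In \cite{CLM,AB} the vorticity of each layer is brought back to zero with the help of the force. We use the amplitude of the previous wave as a shooting parameter instead.

\subsection{Main results}

Our first theorem gives the singularity.

\begin{Theorem}\label{thm1}
Let $\gamma>1$ and $0<\varepsilon<\frac12$. There exist $T^*\in(0,\varepsilon)$, a solution $(\rho,u,S)\in C^\infty([0,T^*)\times\T)$ of \eqref{Euler} and a particle path $x(t)$ such that, on $[0,T^*)\times\T$,
\begin{gather}
|\rho-1|+|u|+|S|+|\dv u|+|\nabla P|\le\varepsilon,\label{small}\\
|\nabla\rho|+|\nabla u|+|\nabla S|\le\varepsilon\min\{1,|x-x(t)|\}^{-\varepsilon},\label{rate}
\end{gather}
while along a sequence $t_j\uparrow T^*$
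\begin{equation}\label{blow}
\min\{|\nabla\rho|,\ |\nabla S|,\ |\curl u|\}\,(t_j,x(t_j))\longrightarrow\infty.
\end{equation}
\end{Theorem}

\begin{Remark}
The sound speed is close to $1$, so the Mach number is as small as we please. Adding a variable on which nothing depends gives a singular solution on $\mathbb T^3$. A variable entropy is essential in the plane: for isentropic flow $\omega/\rho$ is transported, so \eqref{small} would keep the vorticity bounded.
\end{Remark}

Our second theorem describes the solution at the singular time. It shows that smoothness is lost while $\nabla\rho$ remains in $L^p$, as is assumed in \cite{CY}.

\begin{Theorem}\label{thm2}
The solution of Theorem \ref{thm1} can be chosen with the following properties. It extends continuously to $[0,T^*]\times\T$, is bounded in $W^{1,p}(\T)$ for every $p<2/\varepsilon$, and is smooth on $[0,T^*]\times\T$ except at the single point $(T^*,x(T^*))$. The energy
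\[
E(t)=\int_{\T}\Big(\frac12\rho|u|^2+\frac{P}{\gamma-1}\Big)dx
\]
satisfies $E(t)=E(0)$ for all $t\in[0,T^*]$.
\end{Theorem}

\begin{Remark}
We make no claim about the stability of the singularity or about continuation past $T^*$.
\end{Remark}

\section{Lagrangian coordinates and a local energy lemma}\label{sec2}

We write $v^\perp=(-v_2,v_1)$ and $v\wedge w=v^\perp\cdot w$, and $|x|$ is the distance to $0$ on $\T$.

\subsection{A local energy lemma}
For $0<\theta\le\frac14$ put
\[
W(x)=\min\{1,|x|\}^{-\theta},\qquad \|f\|_\sigma=\|e^{-\sigma t}f\|_{L^2((0,T)\times\T)},\qquad \|f\|=\|f\|_0 .
\]
The weights $W^{\pm2}$ belong to the Muckenhoupt class $A_2$, on $\T$ and on $\R\times\T$, uniformly in $\theta$. Hence Calder\'on--Zygmund operators are bounded on $L^2(W^{\pm2})$ uniformly in $\theta$ \cite[Ch.~V]{St}. Also $\|W\|_{L^6}\le C$. In this subsection and in Section \ref{sec3}, $D$ is the gradient in $x$, $\partial=(\partial_t,D)$ and $g_0=\operatorname{diag}(1,-1,-1)$. The multiplier below is of the kind introduced by Morawetz \cite{Mo}.

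\begin{Lemma}\label{lem_wave}
There are $\theta_1,\delta_1,C>0$ with the following property. Let $\theta\le\theta_1$, $T\le1$, $\sigma\ge1$, and let $g^{\mu\nu}$ be smooth and symmetric, with $|g-g_0|\le\delta_1$ and $|\partial g|\le\delta_1W$. If $w$ is smooth, $\partial_\mu(g^{\mu\nu}\partial_\nu w)=f$, and $w=w_t=0$ at $t=0$, then
\[
\|W\partial w\|_\sigma+\sqrt\sigma\,\|\partial w\|_\sigma\le C\|W^{-1}f\|_\sigma .
\]
\end{Lemma}

\begin{proof}
For $t>T$ put $g(t)=g(T)$ and $f=0$, and continue $w$. Its energy is constant for $t>T$. We take all norms over $t>0$ and set $\mathsf X=\|W\partial w\|_\sigma$, $\mathsf F=\|W^{-1}f\|_\sigma$. Then
\[
I:=\iint e^{-2\sigma t}\big(|f||\partial w|+|\partial g||\partial w|^2\big)\le\mathsf F\mathsf X+\delta_1\mathsf X^2 .
\]
Multiplying the equation by $e^{-2\sigma t}w_t$ gives
\begin{equation}\label{w1}
\sigma\|\partial w\|_\sigma^2\le CI .
\end{equation}

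Let $Z(x)$ be a vector field on $\T$ which equals $W^2x$ for $|x|\le1$ and is uniformly Lipschitz elsewhere. Multiply the equation by $e^{-2\sigma t}Z\cdot Dw$ and integrate by parts. Apart from terms bounded by $CI+C\sigma\|\partial w\|_\sigma^2$, we obtain the integral of $e^{-2\sigma t}$ times
\[
-g^{i\nu}\partial_\nu w\,D_iZ^jD_jw+\tfrac12(\dv Z)\,g^{\mu\nu}\partial_\mu w\,\partial_\nu w .
\]
For $|x|\le1$ we have $D_iZ^j=W^2(\delta_{ij}+O(\theta))$, so this expression equals $W^2\big(w_t^2+O(\theta+\delta_1)|\partial w|^2\big)$. With \eqref{w1},
\begin{equation}\label{w2}
\|Ww_t\|_\sigma^2\le C(\theta+\delta_1)\mathsf X^2+C\mathsf F\mathsf X .
\end{equation}

It remains to bound $Dw$ by $w_t$. Put $k^\mu=(g-g_0)^{\mu\nu}\partial_\nu w$. Let a hat denote multiplication by $e^{-\sigma t}$ and extension by zero to $t<0$. On $\R\times\T$ the equation becomes
\[
(\partial_t^2+\Delta-\sigma^2)\widehat w=2\partial_t\widehat{w_t}+(\partial_t+\sigma)\widehat{k^0}+D_i\widehat{k^i}-\widehat f .
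\]
Let $\mathcal G=D(\partial_t^2+\Delta-\sigma^2)^{-1}$. The operators $\mathcal G\partial_t$, $\mathcal GD_i$ and $\sigma\mathcal G$ are Calder\'on--Zygmund operators, uniformly in $\sigma$. Moreover $\mathcal G$ maps $L^2_tH^{-1/2}_x$ to $L^2_tH^{1/2}_x$, and $H^{1/2}\subset L^4\subset L^2(W^2)$. By this embedding and its dual, $\|W\mathcal G\widehat f\|_{L^2}\le C\mathsf F$. Therefore
\[
\mathsf X\le C\|Ww_t\|_\sigma+C\delta_1\mathsf X+C\mathsf F .
\]
For small $\theta_1$ and $\delta_1$, this and \eqref{w2} give $\mathsf X\le C\mathsf F$. Then \eqref{w1} completes the proof.
\end{proof}

\subsection{Lagrangian coordinates}
Fix a smooth function $m(a)>0$ on $\T$. We consider maps $X(t,a)$ with $X-a$ periodic in $a$. A dot denotes the time derivative at fixed $a$, while $\nabla$ and $\dv$ now act in $a$. Put $F=\nabla X$ and $d=\det F$. If $d>0$, then $X(t,\cdot)$ is a covering of degree one, hence a diffeomorphism. Define
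\begin{equation}\label{lag}
u\circ X=\dot X,\qquad \rho\circ X=m/d,\qquad S\circ X=-\gamma\log m .
\end{equation}
Then $P\circ X=\gamma^{-1}d^{-\gamma}$, and \eqref{Euler} is equivalent to
\[
\cE(X):=mF^T\ddot X+\nabla h(d)=0,\qquad h(d)=\frac{d^{1-\gamma}}{\gamma-1}.
\]
For any $X$, whether or not it is a solution, let $D=F^{-T}\nabla$ be the Eulerian gradient and put
\[
U=\dot FF^{-1},\quad V=\ddot FF^{-1},\quad \cP=-m\ddot X,\quad H=(\nabla\cP)F^{-1},\quad b=d^{1-\gamma}.
\]
The weight $W$ is always evaluated at $X(t,a)-X(t,0)$. The linearized operator is
\[
L\xi=\cL\xi-\nabla(b\dv\xi),\qquad \cL\xi=mF^T(F\xi)^{\cdot\cdot}+(\nabla\cP)^TF\xi .
\]

Given a constant vector $e$, put
\[
v=Fe,\qquad\beta=|v|^2,\qquad c=\partial_em/m,\qquad G=c\,\ddot X\cdot v .
\]
For every function $y$ we have
\begin{equation}\label{vec}
m(yv)^{\cdot\cdot}+y\,\partial_e\cP=m\big(\ddot y\,v+2\dot y\,\dot v-cy\ddot X\big).
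\end{equation}
The scalar product of \eqref{vec} with $v$ is $e\cdot\cL(ye)=m[(\beta\dot y)^\cdot-Gy]$. The amplitude of a short wave will therefore solve
\begin{equation}\label{ode}
(\beta\dot y)^\cdot=Gy .
\end{equation}
This is the amplitude equation of geometric optics; compare \cite{LH}. For a solution of \eqref{ode}, the vector \eqref{vec} equals $mBv^\perp/\beta$, where
\begin{equation}\label{B}
B=2\dot y\;v\wedge\dot v-cy\;v\wedge\ddot X .
\end{equation}

\subsection{The iteration}
Fix $\theta\le\min\{\theta_1,\varepsilon\}$ and a small $\delta>0$, depending on $\gamma$ and $\varepsilon$. Fix also $m=1+\delta_0\sin a_1$ with $0<\delta_0\ll\delta$, and a small time $T_0<\varepsilon$. These are specified in Section \ref{sec6}. The large constant $A$ is chosen in Section \ref{sec5}.

\begin{Definition}\label{def}
Let $M$ be large, let $Q$ be a positive integer, and put $\tau=M^{-A}$. A \emph{stage of size $(M,Q)$} consists of a smooth map $X$ on $[0,T]\times\T$, a time $t_0\in[0,T-2/M]$, a unit vector $e$, and a positive solution $y_0$ of \eqref{ode} at $a=0$ on $[t_0,T]$, such that:
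\begin{itemize}
\item[(S1)] $\frac12T_0+M^{-1}\le T\le T_0$, $\ \|X-a\|_{C^n}\le M^{n+1}$ for $n\le500Q$, and
\[
|F|\le M^{6A/Q},\qquad |\cE(X)|\le M^{-2Q}.
\]
\item[(S2)] With $\delta_M=\delta-M^{-1}$, and for all $z\in\R^2$,
\begin{gather*}
|d-1|,\ |\dot d|,\ |\dot X|,\ |\ddot X|\le\delta_M,\qquad |U|,\ |V|,\ |Dm|\le\delta_MW^{1/2},\\
z\cdot Hz\le\delta_M|z|^2 .
\end{gather*}
\item[(S3)] $y_0(T)=1$, $\ |\dot y_0|\le My_0$, $\ y_0(s)\le My_0(t)$ for $s\le t$, and $|B|\ge y_0/M$ at $a=0$. Either $t_0=0$, or $y_0\le e^{-(\log M)^2}$ on $[t_0,t_0+1/M]$.
\item[(S4)] At $(t,a)=(T,0)$ we have $G=0$, $\ |\dot G|\ge1/M$ and $\beta\dot y_0=-\frac12\tau^2\dot G$.
\end{itemize}
\end{Definition}

Thus $X$ is an approximate solution. By (S3) it can amplify a wave from a negligible size, and by (S4) this wave is almost at rest at time $T$. A stage of size $(M,Q+1)$ is also a stage of size $(M,Q)$. Quantities belonging to the next stage carry the subscript $+$.

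\begin{Proposition}\label{prop_it}
There are constants $A,Q_0,C$ and, for each $Q\ge Q_0$, a number $M_*(Q)$ with the following property. Given a stage of size $(M,Q)$ with $M\ge M_*(Q)$, put $\lambda=M^Q$. Then there is a stage of size $(\lambda^2,Q+1)$ with $t_{0+}=T-\tau<T_+<T$ such that:
\begin{itemize}
\item[(a)] $|X_+-X|\le\lambda^{-1/2}$ everywhere. For $n\le Q/C$, the derivatives of order $n$ of $X_+-X$ are bounded by $\lambda^{-1/2}$ on $\{|a|\ge1/M\}$ and, if $t_0>0$, on $\{t\le t_0\}$.
\item[(b)] At $(t,a)=(T-2\tau,0)$ we have $|D_+m|\ge M$ and $|U_+-U_+^T|\ge M$.
\end{itemize}
\end{Proposition}

Sections \ref{sec3}--\ref{sec5} prove this proposition. We use the scales
\[
\tau=M^{-A},\qquad \ell=M^{-A_1},\qquad \Lambda=M^{A_2}\ge\ell^{-1},\qquad\lambda=M^Q,
\]
where $A,A_1,A_2,Q_0$ are chosen in this order. \emph{The exponent $C$ in $M^C$ or $\Lambda^C$ never depends on $M$ or $Q$.} In $M^C$ it may depend on $A$, except in Section \ref{sec5}, but not on $A_1$ or $A_2$. Multiplicative constants that depend on $Q$ or $T_0$ are at most $M$, because $M\ge M_*(Q)$.

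By (S1), the $n$-th derivatives of all the coefficients above are bounded by $M^{C(n+1)}$. Interpolating $\cE$ between $C^0$ and $C^{2n}$ gives
\begin{equation}\label{res}
\|\cE(X)\|_{C^n}\le\lambda^{-1}M^{C(n+1)},\qquad n\le200Q .
\end{equation}
Since $Dh(d)=\cP+F^{-T}\cE$, it follows from (S2) and \eqref{res} that
\begin{equation}\label{Dh}
|Dh(d)|\le C\delta,\qquad |H|+|D^2h(d)|\le C\delta W^{1/2}.
\end{equation}

\section{The linearized equations}\label{sec3}

For functions of $(t,a)$ put $|f|_s=\max_{n\le s}\Lambda^{-n}\sup|\partial_{t,a}^nf|$.

\begin{Proposition}\label{prop_lin}
Let $X$ satisfy {\rm(S1)} and {\rm(S2)}, and let $A_2$ be large. There is a linear map $R\mapsto\xi$ such that $L\xi=R$ on $[0,T]\times\T$ and
\[
|\xi|_s\le\Lambda^C|R|_{s+3},\qquad 2\le s\le200Q-3 .
\]
\end{Proposition}

\begin{proof}
By density we may assume that $R$ is smooth. We regard functions of $(t,a)$ also as functions of $t$ and $x=X(t,a)-X(t,0)$. The dot then becomes $\partial_t+w\cdot D$ with $w=\dot X-\dot X(t,0)$. We have $Dw=U$, $D\dot w=V$ and $\dot U=V-U^2$. The measures $dx$ and $da$ are comparable. With $\eta=F\xi$ and $R^\flat=F^{-T}R$, the equation reads
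\begin{equation}\label{linE}
m\ddot\eta+H^T\eta-D\big(bd\,\Dv(\eta/d)\big)=R^\flat,
\end{equation}
where $\Dv$ is the divergence in $x$.

\smallskip
\emph{Step 1: splitting.}
We look for $\eta=\zeta+D\phi$ with $\zeta=F\xi_0$ and $\dv\xi_0=0$, that is, $\Dv(\zeta/d)=0$. From $(D\phi)^\cdot=D\dot\phi-U^TD\phi$ we get
\[
(D\phi)^{\cdot\cdot}=D\ddot\phi-2(U^TD\phi)^\cdot+(V-2U^2)^TD\phi .
\]
Hence \eqref{linE} holds if, for some $\psi$,
\begin{align}
m\ddot\phi-b\Delta\phi-Dh(d)\cdot D\phi&=\psi,\label{A}\\
m\ddot\zeta+H^T\zeta+D\psi&=R^\flat+\cC\phi,\label{V}
\end{align}
where
\[
\cC\phi=\ddot\phi\,Dm+2(mU^TD\phi)^\cdot-\big(H+mV-2mU^2\big)^TD\phi .
\]
Given $\psi$ with zero mean in $x$, solve \eqref{A} with zero Cauchy data at $t=0$. Then solve \eqref{V} with $\zeta(0)=\zeta(T)=0$ and a new pressure $\psi^*$ of zero mean. We seek a fixed point of the affine map $\psi\mapsto\psi^*$.

The second problem is solvable. On $H_0^1(0,T;L^2_{\dv})$ it has the bilinear form
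\[
\mathcal B(\xi_0,\xi_1)=\iint m(F\xi_0)^\cdot\cdot(F\xi_1)^\cdot-F\xi_0\cdot(\nabla\cP)\xi_1\,da\,dt .
\]
By (S2) and $T\le1$,
\begin{equation}\label{coer}
\mathcal B(\xi_0,\xi_0)=\iint m|\dot\zeta|^2-\zeta\cdot H\zeta\,da\,dt\ge\tfrac12\iint|\dot\zeta|^2\,da\,dt ,
\end{equation}
so the Lax--Milgram theorem applies. The solution is smooth in $a$ by difference quotients, and then in $t$ by the equation.

To find $\psi^*$, note that $\ddot\zeta=F\ddot\xi_0+2U\dot\zeta+(V-2U^2)\zeta$ and $\dv\ddot\xi_0=0$. With $\mathbb Q=D\Delta^{-1}\Dv$ this gives
\begin{equation}\label{pres}
\begin{split}
D\psi^*&=\mathbb Q\Big[\Big(1-\frac1{md}\Big)D\psi^*+\frac{\mathcal S}{md}\Big],\\
\mathcal S&=R^\flat+\cC\phi-2mU\dot\zeta-(H^T+mV-2mU^2)\zeta .
\end{split}
\end{equation}
We shall use the norms $N_j(\psi)=\|W^{-1}D^{j+1}\psi\|_{\sigma_j}$, with $\sigma_j$ depending only on $j$.

\smallskip
\emph{Step 2: the lowest norm.}
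In this step the constants depend only on $\gamma$. By the H\"older and Sobolev inequalities, a function $f$ of zero mean on $\T$ satisfies
\begin{equation}\label{poin}
\|Wf\|_{L^2}\le C\|f\|_{L^6}\le C\|Df\|_{L^{3/2}}\le C\|W^{-1}Df\|_{L^2}.
\end{equation}
Divide \eqref{A} by $m$ and write it as
\begin{equation}\label{A2}
g^{\mu\nu}\partial_\mu\partial_\nu\phi+\mathbf b\cdot D\phi=\psi/m,
\end{equation}
where $g^{00}=1$, $g^{0i}=w^i$, $g^{ij}=w^iw^j-(b/m)\delta^{ij}$ and $\mathbf b=\dot w-Dh(d)/m$. By (S2) and \eqref{Dh},
\[
|g-g_0|+|\mathbf b|\le C\delta,\qquad|\partial g|+|D\mathbf b|\le C\delta W .
\]
Since $g^{00}$ is constant, differentiating \eqref{A2} gives
\[
\partial_\mu(g^{\mu\nu}\partial_\nu D_k\phi)=D_k(\psi/m)+O(W)\big(|\partial D\phi|+|D\phi|\big).
\]
Apply Lemma \ref{lem_wave} with a large fixed $\sigma_0$, which absorbs the last term. Using \eqref{poin}, and \eqref{A} for $\ddot\phi$, we obtain
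\begin{equation}\label{low}
\|W\partial D\phi\|+\|WD\phi\|+\|W\ddot\phi\|\le CN_0(\psi).
\end{equation}
The coefficients of $\cC$ are bounded by $C\delta W$, so $\|\cC\phi\|\le C\delta N_0(\psi)$. By \eqref{coer},
\[
\|\zeta\|+\|\dot\zeta\|\le C\|R^\flat+\cC\phi\| .
\]
Hence $\|W^{-1}\mathcal S\|\le C\|R^\flat+\cC\phi\|$. The operator $\mathbb Q$ is bounded on $L^2(W^{-2})$ and $|1-md|\le C\delta$. So \eqref{pres} gives, for small $\delta$,
\begin{equation}\label{con0}
N_0(\psi^*)\le\tfrac14N_0(\psi)+C\|R^\flat\| .
\end{equation}

\smallskip
\emph{Step 3: higher norms.}
Let $1\le j\le200Q$. We abbreviate
\[
N_{<j}=\sum_{i<j}M^{C(j-i)}N_i(\psi),\qquad R_{\le j}=\sum_{i\le j}M^{C(j-i+1)}\|\nabla^iR\| .
\]
By (S1) we have $|F|^j+|F^{-1}|^j\le M^C$. The chain rule therefore bounds $|D^jf|$ by $\sum_{i\le j}M^{C(j-i+1)}|\nabla^if|$, and the same holds with $D$ and $\nabla$ exchanged.

Differentiate \eqref{A2} $j+1$ times in $x$. The commutators of top order are bounded by $C_jW|\partial D^{j+1}\phi|$. Lemma \ref{lem_wave} absorbs them when $\sigma_j$ is large. By induction on $j$,
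\begin{equation}\label{hi}
\|\partial D^{j+1}\phi\|_{\sigma_j}\le C_j\sigma_j^{-1/2}N_j(\psi)+N_{<j}.
\end{equation}
Eliminating $\ddot\phi$ by \eqref{A}, we deduce
\begin{equation}\label{hiC}
\|W^{-1}D^j\cC\phi\|_{\sigma_j}\le C_j\sigma_j^{-1/2}N_j(\psi)+N_{<j}.
\end{equation}

For $\zeta$ we gain one derivative. Indeed $\cC\phi=\dot R_1+R_0$, where
\[
R_1=\dot\phi\,Dm+2mU^TD\phi,\qquad R_0=\dot\phi\,U^TDm-(H+mV-2mU^2)^TD\phi
\]
contain only first derivatives of $\phi$. By \eqref{low} and \eqref{hi},
\[
\sum_{i\le j}M^{C(j-i+1)}\big(\|\nabla^iR_1\|+\|\nabla^iR_0\|\big)\le N_{<j},
\]
with a larger exponent $C$ on the right. The weak form of \eqref{V} involves $R_1$ but not $\dot R_1$. Differentiation in $a$ preserves the constraint $\dv\xi_0=0$ and the boundary conditions, and the commutators with $\mathcal B$ contain fewer $a$-derivatives of $\xi_0$. So \eqref{coer} and induction give
\begin{equation}\label{hiz}
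\|D^j\zeta\|+\|D^j\dot\zeta\|\le N_{<j}+R_{\le j}.
\end{equation}

Now differentiate \eqref{pres} $j$ times and absorb the top term as in Step 2. Choose $\sigma_j$ large in \eqref{hiC}. By induction,
\begin{equation}\label{conj}
N_j(\psi^*)\le\tfrac14N_j(\psi)+N_{<j}+R_{\le j}.
\end{equation}

\smallskip
\emph{Step 4: conclusion.}
If $A_2$ is large, \eqref{con0} and \eqref{conj} show that $\psi\mapsto\psi^*$ is a contraction for the norm $\sum_{j\le s+2}\Lambda^{-j}N_j$. The iterates starting from $\psi=0$ converge to a fixed point, which is linear in $R$ and independent of $s$. By \eqref{low}, \eqref{hi} and \eqref{hiz}, the corresponding $\xi$ satisfies
\[
\Lambda^{-j}\big(\|\nabla^j\xi\|+\|\nabla^j\dot\xi\|\big)\le\Lambda^C|R|_{s+3},\qquad j\le s+2 .
\]
The equation $L\xi=R$ expresses $\ddot\xi$ as $b(mF^TF)^{-1}\nabla\dv\xi$, plus terms of lower order and a term in $R$. Each exchange of two time derivatives for two space derivatives thus costs a factor $C\sup|F|^2$ at top order, and all the exchanges together cost $M^C$. The terms of lower order gain $M^C/\Lambda$. This bounds all space-time derivatives of order at most $s+2$ in $L^2$. Sobolev embedding completes the proof.
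\end{proof}

\section{Adding one wave}\label{sec4}

Fix a stage of size $(M,Q)$. By (S3), $B$ has a constant sign at $a=0$. Let $\alpha$ be any number with
\begin{equation}\label{alpha}
|\alpha|\le\tau^{-5},\qquad\alpha B\ge0\ \text{ at }a=0 .
\end{equation}
In this section we construct a map $X_+$ on $[0,T]\times\T$ which depends continuously on $\alpha$ and satisfies the bounds on $X$ in (S1) and (S2) for the size $(\lambda^2,Q+1)$.

\subsection{The leading term}
Write \eqref{ode} as a system for $(y,\beta\dot y)$. At $a=0$ it has the solutions
\[
\frac{y_0(t)}{y_0(s)}\qquad\text{and}\qquad y_0(t)y_0(s)\int_s^t\frac{dr}{\beta y_0^2}.
\]
By (S3), its propagator from $s$ to $t\ge s$ is therefore bounded by $M^Cy_0(t)/y_0(s)$. The coefficients at $a$ differ from those at $0$ by $M^C|a|$. If $A_1$ is large, Duhamel's formula and Gronwall's inequality give the same bound for the propagator at every $|a|\le\ell$.

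For $|a|\le\ell$ let $y(t,a)$ solve \eqref{ode} with the same values of $(y,\beta\dot y)$ at $t_0$ as $y_0$. The same argument gives $|y-y_0|+|\dot y-\dot y_0|\le M^C\ell\,y_0$. Hence, for large $A_1$,
\begin{equation}\label{sign}
0<y\le2y_0,\qquad\alpha B\ge0\qquad\text{on }[t_0,T]\times\{|a|\le\ell\}.
\end{equation}
Differentiating the equation, we also get $|\partial_{t,a}^ny|\le M^{C(n+1)}y_0$.

Choose a smooth $2\pi$-periodic function $\Theta(\varphi)$ of zero mean with
\[
\Theta'(0)=1,\qquad-\ell\le\Theta'\le1,\qquad\|\Theta\|_{C^n}\le C_n\ell^{-n}.
\]
For example, let $\Theta'$ be a bump of width $\ell$ minus its mean, suitably normalized. Let $0\le\chi\le1$ be the product of two standard cutoffs. The first is supported in $|a|<\ell$ and equals $1$ near $a=0$. The second vanishes for $t\le t_0+\frac1{2M}$ and equals $1$ for $t\ge t_0+\frac1M$; it is omitted if $t_0=0$. Put
\[
\xi^{(0)}(t,a,\varphi)=\lambda^{-1}\alpha\,\chi\,y\,\Theta(\varphi)\,e,\qquad\mathcal R=(e\cdot\cL\xi^{(0)})\,e .
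\]
By \eqref{ode}, $\mathcal R$ vanishes except where $\dot\chi\ne0$ or $\ddot\chi\ne0$. By (S3), $|\mathcal R|\le\Lambda^Ce^{-(\log M)^2}$, and so $|\mathcal R|\le\lambda^{-10Q}$.

\subsection{The corrections}
Let $\eta=F\xi$. Then $\det(F+\nabla\eta)=d+\Xi$ with $\Xi=\dv(d\xi)+\det\nabla\eta$. For any function $q$, a direct expansion gives $\cE(X+\eta)=E_1+\nabla E_2$, where
\begin{align*}
E_1&=\cE(X)+\cL\xi+\nabla q+m(\nabla\eta)^T\ddot\eta,\\
E_2&=h(d+\Xi)-h(d)-\cP\cdot\eta-q .
\end{align*}
We let $\xi$ and $q$ depend also on a periodic variable $\varphi$, to be evaluated at $\lambda e^\perp\cdot a$. Thus $\nabla$ is replaced by $\nabla+\lambda e^\perp\partial_\varphi$. We also subtract $\mathcal R$ from $E_1$. Using $\nabla h(d)=F^T\cP+\cE(X)$, we obtain
\begin{align*}
E_1={}&\cE(X)-\mathcal R+\cL\xi+\nabla q+m(\nabla\eta)^T\ddot\eta
+\lambda e^\perp\big(\partial_\varphi q+m\,\partial_\varphi\eta\cdot\ddot\eta\big),\\
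E_2={}&-b\big(\dv\xi+\lambda e^\perp\cdot\partial_\varphi\xi\big)-q+\xi\cdot\cE(X)\\
&+h'(d)\big(\det\nabla\eta+\lambda\,\partial_e\eta\wedge\partial_\varphi\eta\big)+\mathcal T,\\
\Xi={}&\dv(d\xi)+\lambda d\,e^\perp\cdot\partial_\varphi\xi+\det\nabla\eta+\lambda\,\partial_e\eta\wedge\partial_\varphi\eta,
\end{align*}
with $\mathcal T=h(d+\Xi)-h(d)-h'(d)\Xi$.

Write $f=\bar f+\tilde f$, where $\bar f$ is the mean in $\varphi$. We work with functions for which $\tilde f$ vanishes when $|a|\ge\ell$ and, if $t_0>0$, when $t\le t_0+\frac1{2M}$. We use the norms
\[
[f]_s=\max_{n\le s}\Lambda^{-n}\sup\Big(|\partial^n\bar f|+\frac{|\partial^n\tilde f|}{\min\{1,y_0\}}\Big),\qquad\partial=\partial_{t,a,\varphi}.
\]
They satisfy $[fg]_s\le C_s[f]_s[g]_s$. The term $\mathcal T$ is estimated through its power series in $\Xi$, which starts with $\Xi^2$. We write $f\lesssim\varrho$ for $[f]_s\le\Lambda^C\varrho$, where $s$ starts at $200Q-10$ and decreases as derivatives are used.

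Start from $\xi=\xi^{(0)}$ and $q=0$. By \eqref{res}, we have $E_1,E_2\lesssim\lambda^{-1}$ and $e\cdot\tilde E_1\lesssim\lambda^{-2}$. Throughout the construction we shall have
\begin{equation}\label{stand}
\xi\lesssim\lambda^{-1},\qquad e^\perp\cdot\tilde\xi\lesssim\lambda^{-2},\qquad\text{and hence}\qquad\Xi\lesssim\lambda^{-1}.
\end{equation}
Let $\varrho=[E_1]_s+[E_2]_s$. One cycle consists of three corrections. In each of them $E_1$ and $E_2$ denote the current errors.

\smallskip
(i) Add $ze$ to $\xi$, where $m[(\beta\dot z)^\cdot-Gz]=-e\cdot\tilde E_1$ with zero data at $t_0$. The propagator bound gives $z\lesssim\varrho$. The term of $E_1$ with the factor $\lambda$ is parallel to $e^\perp$, and $e^\perp\cdot\partial_\varphi(ze)=0$. So after this step
\[
e\cdot\tilde E_1\lesssim\lambda^{-1}\varrho,\qquad E_1,E_2\lesssim\varrho .
\]

(ii) By Proposition \ref{prop_lin}, solve $L\xi^\sharp=-\bar E_1-\nabla\bar E_2$ on $[0,T]\times\T$. Add $\xi^\sharp$ to $\xi$ and $\bar E_2-b\dv\xi^\sharp$ to $q$. Both are $\lesssim\varrho$ and independent of $\varphi$. The linear terms cancel $\bar E_1$ and $\bar E_2$. With $\eta^\sharp=F\xi^\sharp$, the only other changes that are not $\lesssim\lambda^{-1}\varrho$ are
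\[
\lambda m(\partial_\varphi\eta\cdot\ddot\eta^\sharp)\,e^\perp\ \text{ in }E_1,\qquad\lambda h'(d)\,\partial_e\eta^\sharp\wedge\partial_\varphi\eta\ \text{ in }E_2 .
\]
These have zero mean and are $\lesssim\varrho$. After this step
\[
e\cdot\tilde E_1,\ \bar E_1,\ \bar E_2\lesssim\lambda^{-1}\varrho,\qquad e^\perp\cdot\tilde E_1,\ \tilde E_2\lesssim\varrho .
\]

(iii) Add $-\lambda^{-1}\partial_\varphi^{-1}(e^\perp\cdot\tilde E_1)$ to $q$, and add $(\lambda b)^{-1}(\partial_\varphi^{-1}\tilde E_2)\,e^\perp$ to $\xi$. Both are $\lesssim\lambda^{-1}\varrho$. They cancel $e^\perp\cdot\tilde E_1$ and $\tilde E_2$. By \eqref{stand}, all other changes are $\lesssim\lambda^{-1}\varrho$.

\smallskip
A cycle uses at most $15$ derivatives and multiplies $\varrho$ by at most $\lambda^{-1}\Lambda^C$. The first cycle preserves \eqref{stand} with a larger exponent. Once $Q_0$ is large, the later increments are too small to change that exponent, so $C$ is the same in all later cycles. We take $Q_0$ so large that $\lambda^{-1}\Lambda^C\le\lambda^{-1/2}$, and we perform $9Q$ cycles. At least $60Q$ derivatives remain, and
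\begin{equation}\label{fin}
[E_1]_{60Q}+[E_2]_{60Q}\le\lambda^{-9Q/2},\qquad\bar\xi\lesssim\lambda^{-1},\qquad\tilde\xi-\xi^{(0)}\lesssim\lambda^{-2}.
\end{equation}

Put $Y=X+F\xi(t,a,\lambda e^\perp\cdot a)$. This is well defined on $\T$, because $\tilde\xi$ is supported in $|a|\le\ell$. We have $|\cE(Y)|\le\lambda^{3-9Q/2}$ and $\|Y-a\|_{C^n}\le\lambda^{1+3n/2}$ for $n\le11Q$.

To restore the lost derivatives we smooth $Y$. Let $\mathsf S$ be Seeley's extension operator \cite{Se} in $t$, followed by a smooth Fourier cutoff at frequency $\lambda^2$. Then
\[
\|\mathsf Sf\|_{C^n}\le C_n\lambda^{2n}\|f\|_{C^0},\qquad\|f-\mathsf Sf\|_{C^n}\le C_{n,k}\lambda^{-2k}\|f\|_{C^{n+k}} .
\]
Define $X_+=a+\mathsf S(Y-a)$. Taking $k=10Q$ gives
\begin{equation}\label{smooth}
\|X_+-Y\|_{C^n}\le\lambda^{2-5Q+3n/2},\qquad n\le Q .
\end{equation}
Hence $|\cE(X_+)|\le\lambda^{-4(Q+1)}$ and $\|X_+-a\|_{C^n}\le\lambda^{2(n+1)}$ for $n\le500(Q+1)$. Assertion (a) of Proposition \ref{prop_it} follows from \eqref{fin} and \eqref{smooth}. The linear solution operators used above do not depend on $\alpha$, and there are finitely many steps. So $X_+$ depends continuously on $\alpha$ in every $C^n$.

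\subsection{The bounds for the new map}
Put $J=e\otimes e^\perp$, so that $J^2=0$, and put $\Sigma=\alpha\chi y\,\Theta'(\lambda e^\perp\cdot a)$. The phase does not depend on $t$. So \eqref{stand}, \eqref{fin} and \eqref{smooth} give
\begin{equation}\label{newF}
\begin{gathered}
X_+=X+O(\lambda^{-1/2}),\qquad d_+=d+O(\lambda^{-1/2}),\\
F_+=F(I+\Sigma J)+O(\lambda^{-1/2}),
\end{gathered}
\end{equation}
and these relations may be differentiated four times in $t$. In particular $|F_+|\le M^{6A}\le(\lambda^2)^{6A/(Q+1)}$, as (S1) requires.

We turn to (S2). Since $M^{-1}-CM^{-2}\ge\lambda^{-2}$, errors of size $CM^{-2}$ are allowed. The first four bounds follow from \eqref{newF}.

Next consider $U_+$, $V_+$ and $D_+m$. They are bounded by $M^C$, with $C$ independent of $A_1$. For $|a|\le\ell$ we have $W_+\ge(CM^{6A}\ell)^{-\theta}$, so the required bound holds there if $A_1$ is large. For $|a|\ge\ell$ the three quantities change by at most $M^{-2}$. There also $|X(t,a)-X(t,0)|\ge M^{-C}\ell$, and so $W\le(1+M^{-2})W_+$. This proves the weighted bounds.

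Finally, $\nabla\cP_+=\nabla\cP-m(\Sigma v)^{\cdot\cdot}\otimes e^\perp+O(M^C\lambda^{-1/2})$. Use $(I+\Sigma J)^{-1}=I-\Sigma J$ and $F^{-T}e^\perp=v^\perp/d$. By \eqref{vec} and \eqref{B},
\begin{align*}
H_+&=H-d^{-1}\big[m(\Sigma v)^{\cdot\cdot}+\Sigma\,\partial_e\cP\big]\otimes v^\perp+O(M^{-2})\\
&=H-\frac{m\chi}{d\beta}\,\alpha B\,\Theta'\;v^\perp\otimes v^\perp+O(M^{-2}).
\end{align*}
The terms containing $\dot\chi$ or $\ddot\chi$ are part of the error, by (S3). Now $\alpha B\ge0$ by \eqref{sign}, and $\Theta'\ge-\ell$. Hence $H_+\le H+M^C\ell+CM^{-2}$ as quadratic forms. For large $A_1$ this proves the last bound in (S2).

\section{The choice of the amplitude}\label{sec5}

We now choose $\alpha$, $e_+$, $y_{0+}$ and $T_+$ so that (S3) and (S4) hold again. Everything is evaluated at $a=0$. The exponents $C$ in this section come only from the first few $C^n$ bounds in (S1) and from (S3) and (S4). They do not depend on $A$. We fix $A$ so large that all these powers $M^C$ are at most $\tau^{-1/100}$, and we assume $\lambda^{-1/2}\le\tau^{10}$.

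\subsection{The equation for the next wave}
Put $k=\dot G(T)$ and $\beta_T=\beta(T)$. By (S4) we have $|c|\ge M^{-C}$ and $\ddot X\cdot v=0$ at time $T$. By (S3) and (S4), $c\,v\wedge\ddot X$ has the sign of $-B$ at time $T$, and its modulus is at least $1/(2M)$. For $\kappa$ in a fixed interval $[\kappa_1,\kappa_2]\subset(0,1)$, chosen below, put
\begin{equation}\label{choice}
\alpha=-\frac{c\,d\;v\wedge\ddot X}{\kappa\,k^2\tau^4}\bigg|_{t=T},\qquad Z=-\frac{\alpha k\tau^3}{\beta_T}.
\end{equation}
Then \eqref{alpha} holds. Both $|\alpha|\tau^4$ and $|Z|\tau$ lie between $M^{-C}$ and $M^C$.

Write $t=T-\tau+\tau s$, and let a prime denote $d/ds$. Equation \eqref{ode} and (S4) give $\ddot y_0(T)=O(\tau^2M^C)$ and $\dddot y_0(T)=k/\beta_T+O(\tau^2M^C)$. By Taylor's formula, in $C^2([-1,1])$,
\begin{equation}\label{tay}
y_0=y_*-\frac{k\tau^3}{\beta_T}\,p(s)+O(\tau^4M^C),\qquad p(s)=\frac{s^2}2-\frac{s^3}6,
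\end{equation}
where $y_*=1+k\tau^3/(3\beta_T)$. On this interval $\chi=1$, so $\Sigma=\alpha y_0$. Define
\[
z_0=\tau^{1/8},\qquad\hat e=e^\perp+(z_0Z-\alpha y_*)\,e,\qquad e_+=\hat e/|\hat e| .
\]
Let $\hat v,\hat\beta,\hat c,\hat G$ be the quantities associated with $X_+$ and $\hat e$. Normalizing $\hat e$ does not change \eqref{ode}. It divides $\beta$, $G$ and $B$ by $|\hat e|^2$, and $|\hat e|\le\tau^{-5}$.

From now on $0\le s\le1$. By \eqref{newF} and \eqref{tay}, in $C^2$,
\begin{equation}\label{vhat}
\begin{split}
\hat v&=Fe^\perp+Z\big(z_0+p+O(\tau M^C)\big)v+O(\tau^5)\\
&=Z\big[(z_0+p)\,v(T)+O(\tau M^C)\big].
\end{split}
\end{equation}
Also $\hat c=-\alpha c\,(1+O(\tau M^C))$. At time $T$ the vector $\ddot X$ is parallel to $v^\perp$, so
\[
\ddot X\cdot Fe^\perp=\frac{d\;v\wedge\ddot X}{\beta_T}=\frac{\kappa Zk\tau}{c}
\]
by \eqref{choice}. Moreover $\ddot X\cdot v=(k\tau/c)(s-1)+O(\tau^2M^C)$. The first line of \eqref{vhat} now gives
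\[
\ddot X_+\cdot\hat v=\frac{Zk\tau}{c}\big[\kappa-(1-s)(z_0+p)+O(\tau M^C)\big].
\]
Define $z$ and $\mathcal W$ by $\hat\beta=\beta_TZ^2z^2$, $z>0$, and $\tau^2\hat G=\beta_TZ^2\mathcal W$. Then equation \eqref{ode} for the next wave is
\begin{equation}\label{model}
(z^2y')'=\mathcal Wy,
\end{equation}
and, with errors in $C^2$ and $C^1$ respectively,
\begin{equation}\label{zW}
z=z_0+p+O(\tau^{1/2}),\qquad\mathcal W=\kappa-(z_0+p)\,p''+O(\tau^{1/2}).
\end{equation}
For the first relation we used \eqref{vhat} and $\tau M^Cz_0^{-2}\le\tau^{1/2}$.

\subsection{Growth}
The function $\mathsf Y=zy$ satisfies
\[
\mathsf Y''=\frac{\mathcal W+zz''}{z^2}\,\mathsf Y=\frac{\kappa+O(\tau^{1/2})}{z^2}\,\mathsf Y .
\]
Take the solution with $\mathsf Y(0)=\mathsf Y'(0)=1$. It is positive and increasing. Since $z_0/2\le z\le1$, we get
\begin{equation}\label{mono}
y(s_1)\le Cz_0^{-1}y(s_2)\quad(s_1\le s_2).
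\end{equation}
On $[0,\sqrt{z_0}]$ we have $z\le2z_0$. Comparison with a hyperbolic cosine on $[\frac12\sqrt{z_0},\sqrt{z_0}]$ gives, for some constant $c_1>0$,
\begin{equation}\label{grow}
y(s_1)\le Cz_0^{-1}e^{-c_1/\sqrt{z_0}}\,y(s_2)\qquad\big(s_1\le\tfrac12\sqrt{z_0},\ \ s_2\ge\sqrt{z_0}\big).
\end{equation}

The function $\Gamma=\mathsf Y'/\mathsf Y>0$ satisfies $\Gamma'+\Gamma^2\le2\kappa/z^2$. Hence $\Gamma\le C/z_0$ and $|y'|\le Cy/z_0$. By \eqref{zW}, $2z-sz'=2z_0+s^3/6+O(\tau^{1/2})>0$. Therefore $\bar\Gamma=1/s+\sqrt{2\kappa}/z$ satisfies
\[
\bar\Gamma'+\bar\Gamma^2=\frac{2\kappa}{z^2}+\sqrt{2\kappa}\,\frac{2z-sz'}{sz^2}\ge\frac{2\kappa}{z^2},
\]
and comparison gives
\begin{equation}\label{barrier}
-\frac{z'}z\le\frac{y'}y\le\frac1s+\frac{\sqrt{2\kappa}}z-\frac{z'}z .
\end{equation}

\subsection{Shooting}
The polynomial $pp''=s^2(1-s)(3-s)/6$ vanishes at $0$ and $1$. It increases up to $s_0=(3-\sqrt3)/2>\frac12$, and its derivative is negative on $(s_0,1]$. Let $\kappa_0$ be its maximum on $[0,1]$, and let $[\kappa_1,\kappa_2]\subset(0,\kappa_0)$. For large $M$, \eqref{zW} shows that $\mathcal W$ has exactly one zero $s_\kappa$ in $(s_0,1)$. This zero depends continuously on $\kappa$, and $C^{-1}\le\mathcal W'(s_\kappa)\le C$. We claim that $y'/y$ changes sign at $s_\kappa$ as $\kappa$ varies.

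If $\kappa_1$ is small, then $s_{\kappa_1}$ is close to $1$, where $p=\frac13$ and $p'=\frac12$. The right-hand side of \eqref{barrier} is then close to $-\frac12$. So $y'/y\le-\frac14$ at $s_{\kappa_1}$.

Now take $\kappa=\kappa_2$ close to $\kappa_0$. We have $z^2y'=z-z'>0$ at $s=0$, so \eqref{model} gives
\[
z^2y'(s_\kappa)\ge\int_0^{s_\kappa}\mathcal Wy\,ds .
\]
On $[0,\frac12]$ the function $\mathcal W$ is bounded below by a positive absolute constant, and everywhere $\mathcal W\ge-2(\kappa_0-\kappa_2)$. By \eqref{barrier}, the values of $y$ on $[\frac14,1]$ are comparable, with absolute constants. Hence $y'/y\ge C^{-1}$ at $s_{\kappa_2}$, provided $\kappa_0-\kappa_2$ is small. This fixes $\kappa_1$ and $\kappa_2$.

Let $\tau_+=\lambda^{-2A}$. Since $\tau_+/\tau\to0$ as $M\to\infty$, the intermediate value theorem gives $\kappa\in(\kappa_1,\kappa_2)$ such that
\begin{equation}\label{tuned}
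z^2\,\frac{y'}{y}=-\frac12\Big(\frac{\tau_+}\tau\Big)^2\mathcal W'\qquad\text{at }s=s_\kappa .
\end{equation}
For this $\kappa$ put
\[
t_{0+}=T-\tau,\qquad T_+=T-\tau+\tau s_\kappa,\qquad y_{0+}=y/y(s_\kappa),
\]
and restrict $X_+$ to $[0,T_+]$.

\subsection{Proof of Proposition \ref{prop_it}}
Put $M_+=\lambda^2$. We have $T_+-t_{0+}\ge\tau/2\ge2/M_+$ and $T_+\ge\frac12T_0+M_+^{-1}$. The rest of (S1), as well as (S2) and assertion (a), was proved in Section \ref{sec4}.

At time $T_+$ we have $G_+=0$ and $|\dot G_+|=\beta_TZ^2\mathcal W'/(\tau^3|\hat e|^2)\ge1/M_+$. The last condition in (S4) is \eqref{tuned}.

The bounds on $y_{0+}$ in (S3) follow from $|y'|\le Cy/z_0$, \eqref{mono} and \eqref{grow}. Here we use that $z_0^{-1/2}$ is a positive power of $M$, so that it exceeds any multiple of $(\log M_+)^2=(2Q\log M)^2$. For $B$, we have by \eqref{vhat}
\[
|\hat c\;\hat v\wedge\ddot X_+|\ge M^{-C}z_0\tau^{-5},\qquad\Big|\frac{\dot y}{y}\,\hat v\wedge\dot{\hat v}\Big|\le M^Cz_0^{-1}\tau^{-4}.
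\]
The first quantity is more than four times the second. After division by $|\hat e|^2$ we obtain $|B_+|\ge y_{0+}/M_+$.

It remains to prove (b). By \eqref{newF},
\[
D_+m=Dm-\alpha y_0\,\frac{mc}{d}\,v^\perp+O(1),\qquad U_+=U+\frac{\alpha\dot y_0}{d}\,v\otimes v^\perp+O(1).
\]
The time $T-2\tau$ corresponds to $s=-1$. There \eqref{tay} gives $y_0\ge\frac12$ and $|\dot y_0|\ge M^{-C}\tau^2$. Since $|\alpha|\ge M^{-C}\tau^{-4}$ and $|Dm|+|U|\le M^C$, both quantities in (b) are at least $\tau^{-1}\ge M$. \qed

\section{Proof of Theorem \ref{thm1}}\label{sec6}

We first construct an initial stage. Let $m=1+\delta_0\sin a_1$, and let $X_0$ be the smooth local solution of $\cE(X_0)=0$ with
\[
X_0(0,a)=(a_1,\ a_2+\delta_0\cos a_2),\qquad\dot X_0(0,a)=(\delta_0\cos a_1,\ 0).
\]
It exists by \eqref{lag} and the classical local theory for \eqref{Euler} \cite{Ma}. If $\delta_0$ and $T_0$ are small, the bounds in (S2) hold on $[0,T_0]$ with $\delta/2$ in place of $\delta_M$.

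At $(t,a)=(0,0)$ we have $F=I$ and $\ddot X_0=(0,-\delta_0)$. For an exact solution, $G=-c\,\partial_eh(d)/m$. For $e=(1,0)$ we thus find at this point
\[
c=\delta_0,\qquad G=0,\qquad\dot G=-\delta_0^2,\qquad-c\,v\wedge\ddot X_0=\delta_0^2 .
\]
Take $T=T_0$ and $t_0=0$. Choose the unit vector $e$ near $(1,0)$ so that $\ddot X_0\cdot Fe=0$ at $(T,0)$. Define $y_0$ by $y_0(T)=1$ and the last condition in (S4). If $T_0$ is small and $M_0$ is large, then $y_0$ is close to $1$, $\dot y_0$ is close to $0$, and $B$ and $-\dot G$ are close to $\delta_0^2$. So for large $M_0\ge M_*(Q_0)$ we have a stage of size $(M_0,Q_0)$.

Apply Proposition \ref{prop_it} repeatedly. Put $M_{j+1}=M_j^{2Q_j}$. Put $Q_{j+1}=Q_j+1$ if $M_{j+1}\ge M_*(Q_j+1)$, and $Q_{j+1}=Q_j$ otherwise. Then $M_j\ge M_*(Q_j)$ for all $j$, and both $M_j$ and $Q_j$ tend to infinity. We obtain maps $X_j$ and nested intervals $[t_{0,j},T_j]$. Their left endpoints increase strictly and their lengths tend to zero. Let $T^*\in[\frac12T_0,T_0]$ be their common point.

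By assertion (a), the maps $X_j$ converge in $C^n([0,t]\times\T)$ for every $n$ and every $t<T^*$. The limit $X$ is smooth on $[0,T^*)\times\T$. It satisfies $\cE(X)=0$ and the bounds in (S2) with the constant $\delta$. Define $(\rho,u,S)$ by \eqref{lag}, and put $x(t)=X(t,0)$. This is a smooth solution of \eqref{Euler}. Along particle paths,
\begin{gather*}
\dv u=\dot d/d,\qquad\nabla P=-\rho\ddot X,\qquad\nabla u=U,\\
\nabla S=-\gamma\,Dm/m,\qquad\nabla\rho=Dm/d-m\,Dd/d^2,
\end{gather*}
and $|Dd|\le C|\ddot X|$. For small $\delta$ this gives \eqref{small} and \eqref{rate}.

Let $t_j=T_j-2M_j^{-A}$. Then $t_{0,j}<t_j<t_{0,j+1}$, so $t_j\uparrow T^*$. By (b), $|Dm|$ and $|U-U^T|$ are at least $M_j$ at $(t_j,0)$ for the map $X_{j+1}$. By (a), the derivatives of $X-X_{j+1}$ of order at most two are bounded by $2M_{j+1}^{-Q_0/2}$ at this point. So replacing $X_{j+1}$ by $X$ changes both quantities by at most $1$. This proves \eqref{blow}. \qed

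\section{Proof of Theorem \ref{thm2}}

Let $2<p<2/\varepsilon$. By \eqref{small} and \eqref{rate}, the solution is bounded in $W^{1,p}(\T)$. By \eqref{Euler}, its time derivative is bounded in $L^p(\T)$. We may take $p>3$, and then Morrey's inequality on $(0,T^*)\times\T$ gives a continuous extension to $t=T^*$. The energy is constant for $t<T^*$ because the solution is smooth there. By continuity, $E(T^*)=E(0)$.

By (a), the maps $X_j$ converge uniformly on $[0,T^*]\times\T$. They converge with all derivatives on $[0,T^*]\times\{|a|\ge r\}$ for every $r>0$. Let $x_1\ne x(T^*)$. Since $X$ is continuous, the labels of the points $(t,x)$ near $(T^*,x_1)$ with $t<T^*$ satisfy $|a|\ge r$ for some $r>0$. There all derivatives of $X$ are bounded and $d\ge\frac12$. By \eqref{lag}, all derivatives of $(\rho,u,S)$ are bounded near $(T^*,x_1)$, so the solution is smooth up to that point. At $(T^*,x(T^*))$ it is not smooth, by \eqref{blow}. \qed

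\begin{thebibliography}{99}

\bibitem{AB} L. Alp\"oge and T. Buckmaster, \emph{Blowup for the Boussinesq equations with smooth forcing.} Preprint, 2026.

\bibitem{ABC} L. Alp\"oge, T. Buckmaster, and M. P. Coiculescu, \emph{Finite-time singularity formation for the three-dimensional Euler equations.} arXiv:2611.26772.

\bibitem{Br} Y. Brenier, \emph{The least action principle and the related concept of generalized flows for incompressible perfect fluids.} J. Amer. Math. Soc. {\bf 2} (1989), 225--255.

\bibitem{BSV} T. Buckmaster, S. Shkoller, and V. Vicol, \emph{Shock formation and vorticity creation for 3D Euler.} Comm. Pure Appl. Math. {\bf 76} (2023), 1965--2072.

\bibitem{CCSV} J. Chen, G. Cialdea, S. Shkoller, and V. Vicol, \emph{Vorticity blowup in 2D compressible Euler equations.} arXiv:2407.06455.

\bibitem{CH} J. Chen and T. Y. Hou, \emph{Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data, I and II.} arXiv:2210.07191 and arXiv:2305.05660.

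\bibitem{CY} R. M. Chen and C. Yu, \emph{Onsager's energy conservation for inhomogeneous Euler equations.} arXiv:1706.08506.

\bibitem{Chr} D. Christodoulou, \emph{The formation of shocks in 3-dimensional fluids.} European Mathematical Society, Z\"urich, 2007.

\bibitem{CET} P. Constantin, W. E, and E. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation.} Comm. Math. Phys. {\bf 165} (1994), 207--209.

\bibitem{CLM} D. C\'ordoba, A. La\'in-Sanclemente, and L. Mart\'inez-Zoroa, \emph{Vorticity blow-up for the 2D incompressible non-homogeneous Euler equations with uniform $C^{1,\sqrt{4/3}-1-\varepsilon}$ force.} arXiv:2605.29866.

\bibitem{CM} D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force.} arXiv:2309.08495.

\bibitem{Dai} M. Dai, \emph{Finite-time blowup for 2D unforced IPM.} arXiv:2610.06712.

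\bibitem{FGSW} E. Feireisl, P. Gwiazda, A. \'Swierczewska-Gwiazda, and E. Wiedemann, \emph{Regularity and energy conservation for the compressible Euler equations.} Arch. Ration. Mech. Anal. {\bf 223} (2017), 1375--1395.

\bibitem{Axi} \emph{Finite-time blow-up for axisymmetric Euler equations with swirl.} Preprint, 2026. arXiv:2612.10322.

\bibitem{I} P. Isett, \emph{A proof of Onsager's conjecture.} Ann. of Math. {\bf 188} (2018), 871--963.

\bibitem{LS} T. M. Leslie and R. Shvydkoy, \emph{The energy balance relation for weak solutions of the density-dependent Navier--Stokes equations.} J. Differ. Equ. {\bf 261} (2016), 3719--3733.

\bibitem{LH} A. Lifschitz and E. Hameiri, \emph{Local stability conditions in fluid dynamics.} Phys. Fluids A {\bf 3} (1991), 2644--2651.

\bibitem{LSp} J. Luk and J. Speck, \emph{Shock formation in solutions to the 2D compressible Euler equations in the presence of non-zero vorticity.} Invent. Math. {\bf 214} (2018), 1--169.

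\bibitem{Ma} A. Majda, \emph{Compressible fluid flow and systems of conservation laws in several space variables.} Springer, New York, 1984.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, and J. Szeftel, \emph{On the implosion of a compressible fluid, I and II.} Ann. of Math. {\bf 196} (2022), 567--778 and 779--889.

\bibitem{MS} G. M\'etivier and S. Schochet, \emph{The incompressible limit of the non-isentropic Euler equations.} Arch. Ration. Mech. Anal. {\bf 158} (2001), 61--90.

\bibitem{Mo} C. S. Morawetz, \emph{Time decay for the nonlinear Klein--Gordon equation.} Proc. Roy. Soc. London Ser. A {\bf 306} (1968), 291--296.

\bibitem{O} L. Onsager, \emph{Statistical hydrodynamics.} Nuovo Cimento (Supplemento) {\bf 6} (1949), 279--287.

\bibitem{OAI} OpenAI, \emph{Finite time blowup for the Euler equation.} Preprint, 2026.

\bibitem{Se} R. T. Seeley, \emph{Extension of $C^\infty$ functions defined in a half space.} Proc. Amer. Math. Soc. {\bf 15} (1964), 625--626.

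\bibitem{Sid} T. C. Sideris, \emph{Formation of singularities in three-dimensional compressible fluids.} Comm. Math. Phys. {\bf 101} (1985), 475--485.

\bibitem{St} E. M. Stein, \emph{Harmonic analysis.} Princeton University Press, Princeton, 1993.

\bibitem{Z} F. Zheng, \emph{Finite-time blowup of the Euler equation without forcing.} arXiv:2610.02509.

\bibitem{Z2} F. Zheng, \emph{Finite-time blowup of the IPM equation from smooth initial data without forcing.} arXiv:2610.06544.

\end{thebibliography}
\end{document}
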